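\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\bar\sigma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Type II blow-up without symmetry for the Keller--Segel system]{Type II blow-up at a point without symmetry for the Keller--Segel system in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct positive finite-mass solutions of the Keller--Segel system in $\R^n$, $n\ge3$, with a type II singularity at a single point where no mass concentrates. The singularity is a thin filament that pinches off at the Herrero--Vel\'azquez rate. No symmetry is required. In $\R^3$ the phenomenon has codimension at most two: it occurs in every member of an open set of two-parameter families of initial data.
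\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Keller--Segel system
\begin{equation}\label{KS}
\begin{cases}
\partial_tu=\Delta u-\nabla\cdot(u\nabla v)\quad\text{in }\R^n\times(0,T),\\[2pt]
\nabla v=\K_nu:=-\dfrac1{|S^{n-1}|}\displaystyle\int_{\R^n}\frac{x-x'}{|x-x'|^n}\,u(x',t)\,dx',
\end{cases}
\end{equation}
which describes cells attracted by a chemical that they emit, and also self-gravitating Brownian particles. The flow preserves positivity and mass, and commutes with the scaling $u\mapsto\mu^2u(\mu x,\mu^2t)$. A singularity at time $T$ is of \emph{type I} if $(T-t)\|u(t)\|_{L^\infty}$ stays bounded, and of \emph{type II} if it does not.

In the plane, radial solutions with mass above $8\pi$ blow up by concentrating the steady state $U$ at the scale $\lambda(T-t)$, where
\begin{equation}\label{lambda}
U(y)=\frac8{(1+|y|^2)^2},\qquad \lambda(\sigma)=2e^{-\frac{\gamma+2}2}\sqrt\sigma\,e^{-\sqrt{|\ln\sigma|/2}}
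\end{equation}
and $\gamma$ is Euler's constant. This type II regime was discovered by Herrero and Vel\'azquez \cite{HV}, studied further in \cite{RS,CGMN1,BDdPM1}, and shown to be universal in the radial class by Mizoguchi \cite{Mi}.

In three dimensions there is a stable self-similar singularity \cite{GS,LZ}, and Cao, Nguyen, Nouaili and Zaag \cite{CNNZ} recently found an anisotropic one. Both are of type I. For $3\le n\le9$, Mizoguchi and Senba \cite{MS1} proved that a radially decreasing finite-mass solution can only blow up with type I, whereas radial type II blow-up at a point occurs for $n\ge11$ \cite{MS2,HQSW}. To our knowledge, two type II mechanisms have been established for the Cauchy problem when $3\le n\le9$. In the first, a spherical shell falls onto its center and forms a Dirac mass \cite{HMV,CGMN2}. In the second, mass concentrates on a circle in $\R^3$ with cross-section $U$. It was constructed by Hou, Nguyen and Song \cite{HNS}, and by Buseghin, D\'avila, del Pino and Musso \cite{BDdPM2} for several circles and with the sharp rate \eqref{lambda}.

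Both mechanisms rely on a continuous symmetry, which forces all the points of a sphere or a circle to collapse together. The authors of \cite{HNS} expect the ring to be unstable once the symmetry is broken. This leaves open whether type II blow-up in $\R^3$ can persist without symmetry, and whether it can happen without concentration of mass. We answer both questions affirmatively.

\smallskip
\noindent\underline{The pinching filament:} We write $x=(y,z)\in\R^2\times\R^{n-2}$ and $r=|y|$. Let $X$ be the space of continuous functions with $\|f\|_X=\sup(1+|x|^2)|f(x)|<\infty$. The usual contraction argument solves \eqref{KS} locally in time for data in $X$, with uniqueness among solutions bounded by $C(1+r)^{-m}$, $m>1$. Let $B^{d}$ be the closed unit ball of dimension
\[
d=\tfrac16(n-2)(n-1)(n+3),\qquad\text{so that $d=2$ when $n=3$.}
\]

\begin{theorem}\label{main}
Let $n\ge3$. There are $\delta_0>0$, $\theta\in(0,\frac1{32}]$ and a continuous family $(f_a)_{a\in B^d}$ in $X$, made of smooth positive functions with Gaussian decay, with the following property. Every continuous family $(g_a)_{a\in B^d}$ in $X$ with $\sup_a\|g_a-f_a\|_X<\delta_0$ contains a datum whose solution blows up at a finite time $T$ and, after a rigid motion and for $t$ near $T$, satisfies
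\begin{equation}\label{expansion}
u(y,z,t)=W\big(y-\xi(z),\sigma\big)+O\Big(\frac{\sigma^{-\theta/8}}{(\sigma+|y|^2)^{1-\theta}}\Big),\qquad\sigma=T-t+\tau(z),
\end{equation}
uniformly in $\R^n$. Here $W(\cdot,\sigma)$ is a positive radial solution of the planar system at time $\sigma$ before its blow-up, $(1+|z|^4)\tau(z)$ is a positive definite quartic form, and $(1+|z|^4)\xi(z)$ is a quadratic form with values in $\R^2$. Moreover:
\begin{enumerate}
\item[(i)] The origin is the only blow-up point.
\item[(ii)] As $\sigma\to0$, we have $\lambda(\sigma)^2u(\xi(z)+\lambda(\sigma)y,z,t)\to U(y)$ uniformly in $y$. The blow-up is of type II, with
\[
\|u(t)\|_{L^\infty}=\big(2e^{\gamma+2}+o(1)\big)\frac{e^{\sqrt{2|\ln(T-t)|}}}{T-t}.
\]
\item[(iii)] For $t$ near $T$, $|u(\cdot,t)|$ is bounded by a fixed locally integrable function. In particular no mass concentrates.
\end{enumerate}
\end{theorem}

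The functions $g_a$ may be nonnegative, compactly supported and without any symmetry. Thus a small perturbation cannot remove type II blow-up from a two-parameter family in $\R^3$. For data even in $z$, one parameter suffices (Remark \ref{even}). We do not claim that $d$ is optimal, and we do not decide the stability of the rings.

Betterton and Brenner \cite{BB} described a collapsing cylinder formally through a singular time that varies along its axis. For the semilinear heat equation in large dimensions, Collot, Merle and Rapha\"el \cite{CMR} turned a lower dimensional type II solution into an anisotropic point singularity. Our ansatz follows these two ideas. The additional difficulty in \eqref{KS} is the nonlocal attraction between different cross-sections. At wavelength $\lambda$ along the filament it acts at a rate of order $\lambda^{-2}\gg(T-t)^{-1}$, so it is not a small term. The proof has two main ingredients.
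\begin{itemize}
\item We linearize around an \emph{exact} planar solution. We show that, modulo the four modes generated by the symmetries, the linearized flow gains a power of $\sigma$ over the scaling. This gain absorbs all factors $\sigma^{o(1)}$, so no refined expansion of the planar solution is needed.
\item We work with functions holomorphic in $z$, in a shrinking tube of width about $(T-t)^{1/4}$, as in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. Since $\tau$ vanishes to fourth order, this width is far larger than $\lambda$, and the attraction between cross-sections becomes perturbative. The parameter $a$ is used to keep the minimum of $\tau$ degenerate.
\end{itemize}

Section \ref{planar} introduces the planar solution, and Section \ref{inner} treats its linearization. Section \ref{outer} contains the first approximation and the linear theory in $\R^n$. In Section \ref{proof} we solve the nonlinear problem and adjust the parameters.

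\section{The planar solution $W$}\label{planar}
Let $W$ be the solution of \eqref{KS} with $n=2$ and datum $32(1+r^2)^{-3}$, whose mass is $16\pi$. It is positive and radially decreasing. We regard it as a function of the time $\sigma$ left before blow-up, so that $\partial_t=-\partial_\sigma$. We write $\lambda=\lambda(\sigma)$ and $D=(\sigma+r^2)^{1/2}$. In Sections \ref{planar} and \ref{inner}, $\sigma\le\sigma_0$ with $\sigma_0$ small, $\eps>0$ is arbitrary, and constants may depend on $\eps$. Note that $\sigma^{1+\eps}\lesssim\lambda^2=o(\sigma)$.

\subsection{Known asymptotics}
The only result on blow-up that we use is the following theorem of Mizoguchi \cite{Mi}, in the form given in \cite[Theorem 1.1(3)]{BC}. \emph{A nonnegative radial planar solution with finite second moment and mass above $8\pi$ blows up in finite time. It equals $\lambda^{-2}U(y/\lambda)+\widetilde W$, where $\lambda^2\|\widetilde W\|_{L^\infty}\to0$ as $\sigma\to0$, and $\|\widetilde W\|_{L^1(B_R)}\to0$ as $(R,\sigma)\to0$.}

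The partial mass $M=\int_0^rWr'\,dr'\le8$ solves
\[
M_t=M_{rr}+\frac{M-1}rM_r=rW_r+MW.
\]
Since $W$ is decreasing, $r^2W\le2M$ and $r^2W\le\frac83(M(r)-M(r/2))$. Hence $W\lesssim(\lambda+r)^{-2}$, and
\begin{equation}\label{bubble}
M=\frac{4r^2}{\lambda^2+r^2}+o(1),\qquad r^2W=\frac{M(4-M)}2+o(1)\qquad\text{as }(r,\sigma)\to0.
\end{equation}

\subsection{Two monotonicity properties}
The partial mass $\varphi$ of a radial solution of the linearized equation satisfies
\begin{equation}\label{masslin}
\varphi_t=\varphi_{rr}+\frac{M-1}r\varphi_r+W\varphi.
\end{equation}
Time translation and scaling give the solutions $h=M_t$ and $rM_r-2\sigma h$. We set
\[
\Theta=\frac{rM_r}h,\qquad\zeta=\Theta-2\sigma,\qquad q=\frac{\Theta_r}r,\qquad\kappa=\frac9{10}.
\]

\begin{lemma}\label{structure}
We have $h>0$ for $r>0$, and
\begin{equation}\label{qbound}
D^2\lesssim\Theta\lesssim D^2,\qquad\min\Big\{1,\frac{\lambda+r}{\sqrt\sigma}\Big\}^\kappa\lesssim q\le1.
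\end{equation}
The function $\zeta_0=\zeta|_{r=0}$ increases in time to $0$. The functions $W$, $\Theta$ and $q$ satisfy derivative estimates of every order at the scale $\lambda+r$, and
\begin{equation}\label{Wbound}
|W_r|\lesssim\frac W{\lambda+r},\qquad|W_t|\lesssim\frac W{D^2},\qquad W\gtrsim\frac{\lambda^6}{(\lambda+r)^8}.
\end{equation}
\end{lemma}

\begin{proof}
\underline{First Step:} The equation for $M$ reads
\begin{equation}\label{logW}
\frac{rW_r}W=\frac{r^2}\Theta-M.
\end{equation}
At the initial time this gives $\Theta=\frac{(1+r^2)^2}{2(5+r^2)}$ and $q=1-\frac{16}{(5+r^2)^2}$. The function $h/r^2$ solves a linear parabolic equation in $\R^4$, with bounded coefficients on compact time intervals, so it stays positive. For every solution of \eqref{masslin}, the quotient $w=\varphi/h$ solves
\begin{equation}\label{weq}
w_t=w_{rr}+b_0w_r,\qquad b_0=\frac{M-1}r+\frac{2h_r}h=\frac{3-M}r+\frac{2r(1-q)}\Theta.
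\end{equation}
This applies to $w=\zeta$. Differentiating, we obtain an equation in $\R^6$:
\begin{equation}\label{qeq}
q_t=q_{rr}+\Big(\frac{5-M}r+\frac{2r(1-2q)}\Theta\Big)q_r-Wq+\frac{2q(1-q)}\Theta\Big(2-\frac{r^2q}\Theta\Big).
\end{equation}
On compact time intervals the bounds $|\nabla^kW|\lesssim(1+r)^{-6-k}$ propagate. The equation then gives $W=32r^{-6}+O(r^{-8})$, with derivatives, so $\Theta=r^2/2+O(1)$ and $q\to1$ as $r\to\infty$. The maximum principle for $q$ and $1-q$ yields $0<q\le1$.

\underline{Second Step:} At $r=0$ we have $\Theta=2W/W_t$ and $\partial_t\zeta_0=4q\in(0,4]$. Since $W(0,\sigma)\to\infty$, the Lipschitz function $\Theta(0,\sigma)$ tends to $0$, and $\zeta_0$ increases to $0$. Suppose that $\zeta_0(\sigma_1)\le-c\sigma_1$. Then $\Theta(0,\sigma)\le(2-c/2)\sigma$ on $[\sigma_1,2\sigma_1]$, and hence
\[
W(0,\sigma_1)/W(0,2\sigma_1)\ge2^{2/(2-c/2)}.
\]
This ratio tends to $2$ as $\sigma_1\to0$. Therefore $\zeta_0=o(\sigma)$, and
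\[
\sigma\le\Theta\le2\sigma+r^2/2 .
\]

\underline{Third Step:} Let $\rho=r/\sqrt\sigma$, $\mathsf x=\rho^2/4$ and $\hat q=c\rho^\kappa(1+\mathsf x)^{-(\kappa+2)/2}$. We take $c$ so small that $q>\hat q$ at $\sigma=\sigma_0$, and we claim that this inequality persists. Put
\[
g=\frac{\rho\hat q_\rho}{\hat q}=-2+\frac{\kappa+2}{1+\mathsf x}.
\]
A first contact must occur at some $0<r<\infty$. There $q$ and $\rho^2q$ are $O(c)$, and \eqref{qeq}, multiplied by $r^2/q$, gives
\[
0\ge g^2+(4-M)g-r^2W+\Big[\rho g_\rho+(2g+4)\frac{r^2}\Theta-\frac{\rho^2g}2\Big]-O(c)\rho^2.
\]
Since $\Theta\le2\sigma(1+\mathsf x)$, the bracket is at least $4\mathsf x-2(\kappa+2)\mathsf x^2(1+\mathsf x)^{-2}\ge\rho^2/2$. For small $c$ we get
\begin{equation}\label{contact}
0\ge g^2+(4-M)g-r^2W+\rho^2/4.
\end{equation}
For every real $m$ we have $\kappa^2+\kappa m-\frac12m(4-m)\ge\kappa^2-\frac12(2-\kappa)^2>\frac15$. Taking $m=4-M$ and using \eqref{bubble}, we see that \eqref{contact} fails for $\rho\le\rho_1$, with $\rho_1$ small. It fails for $\rho\ge\rho_2$, with $\rho_2$ large, because of the last term. It also fails on $[\rho_1,\rho_2]$ if $\sigma_0$ is small, since $M\to4$ and $r^2W\to0$ there. This proves the claim.

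\underline{Fourth Step:} Fix $r_1>0$ and let $\sigma_1=\min(r_1^2,\sigma_0)$. At time $\sigma_1$ we have $q\gtrsim1$ on $[r_1/4,2r_1]$, so $\zeta-\zeta_0(\sigma_1)\gtrsim r_1^2$ on $[r_1/2,2r_1]$. For $\sigma\le\sigma_1$, this function is a nonnegative supersolution of $\partial_t=\partial_r^2+(3-M)r^{-1}\partial_r$. Propagation of positivity in the annulus gives
\[
\zeta(r_1,\sigma)\ge\zeta_0(\sigma_1)+cr_1^2\qquad(\sigma\le\sigma_1).
\]
Now $\zeta_0(\sigma_1)=o(r_1^2)$ as $r_1\to0$ or $r_1\to\infty$, and $\Theta$ increases in $r$. Thus $\Theta\gtrsim D^2$.

Consequently \eqref{qeq} is a linear equation for $q$ whose coefficients are bounded at the scale $\lambda+r$. Propagation of positivity gives $q\gtrsim1$ for $r^2\ge\sigma$. After decreasing $\sigma_0$, Harnack's inequality in $\R^6$ extends the bound of the third step to $r\le\lambda$. This proves \eqref{qbound}. The derivative estimates are the interior parabolic ones. Finally, \eqref{Wbound} follows from \eqref{logW}, from $M\le8$, and from
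\[
W_t=\frac{h_r}r=\frac W\Theta\Big(2-M+\frac{r^2(1-q)}\Theta\Big).\qedhere
\]
\end{proof}

\subsection{Local analyticity}
Let $W_\mu(y,\sigma)=\mu^2W(\mu y,\mu^2\sigma)$, with $\mu$ near $1$. The linearized equation around a planar solution $V$ is
\begin{equation}\label{lin}
\psi_t=L_V\psi:=\Delta_y\psi-\K_2V\cdot\nabla_y\psi+2V\psi-\nabla_yV\cdot\K_2\psi.
\end{equation}

\begin{lemma}\label{analytic}
Let $\delta=\delta(\sigma_1)=c\sigma_1^{1+\eps}$, with $c=c(\eps)$ small.
\begin{enumerate}
\item[(a)] $W_\mu$ extends holomorphically to $\{|\sigma-\sigma_1|<4\delta,\ |\im y|<4\sqrt\delta\}$. There, for $k\le2$,
\[
|\partial_\mu^kW_\mu|+\sqrt\delta\,|\nabla\partial_\mu^kW_\mu|\lesssim\sigma_1^{-\eps/4}(\sigma_1+|\re y|^2)^{-1}.
\]
\item[(b)] Let $|\sigma'-\sigma_1|<\delta$, $|\im\xi|<\sqrt\delta$, $|\re\xi|\lesssim\sqrt{\sigma_1}$ and $V=W_\mu(y-\xi,\sigma'-t)$. Let $1<m\le2$ and $|f|\le(\sigma_1+r^2)^{-m/2}$ on $\R^2$. The solution of \eqref{lin} with datum $f$ is holomorphic in $(\sigma',\xi)$, and in $(y,t)$ for $|t|<\delta$, $|\arg t|<\pi/4$, $|\im y|^2<|t|$. There
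\[
|\psi|+|t|^{1/2}|\nabla\psi|\lesssim(\sigma_1+|\re y|^2)^{-m/2}.
\]
If $\sqrt\delta\,\nabla f$ obeys the same bound as $f$, then $|t|^{1/2}$ may be replaced by $\sqrt\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For such complex $(y,t)$, the heat kernel and $|t|^{1/2}$ times its gradient preserve the weight $(\sigma_1+r^2)^{-m/2}$. The operator $\K_2$ commutes with imaginary translations and maps this weight to $O(\sigma_1^{(1-m)/2})$. On real points $W_\mu\lesssim\sigma^{-\eps/4}D^{-2}$. So Duhamel's formula for the nonlinear equation, integrated along rays from the time $\sigma_1+100\delta$, is a contraction for $|t|\le200\delta$. Its fixed point depends smoothly on the datum in the weighted norm, and the $\mu$-derivatives of the datum obey the same bound by Lemma \ref{structure}. This gives (a). By (a), the drift in \eqref{lin} is $O(\delta^{-1/2})$, and the other lower order terms have norm $O(\delta^{-1})$ in the weighted space. Picard iteration gives (b).
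\end{proof}

\section{The planar linear theory}\label{inner}
The symmetries provide four solutions $E_j$ of $\psi_t=L_W\psi$. We attach an exponent $\nu_j$ to each:
\[
E_0=\partial_\sigma W,\quad E_1=\partial_\mu W_\mu|_{\mu=1},\quad(E_2,E_3)=\nabla W,\qquad\nu_0=1,\quad\nu_1=0,\quad\nu_2=\nu_3=\tfrac12.
\]
For $\theta>0$ we use the weight
\[
\omega(y,\sigma)=(\sigma+r^2)^{-1+\theta}.
\]

\begin{proposition}\label{gap}
There is $\theta_0\in(0,\frac1{16}]$ such that the following holds for $0<\theta\le\theta_0$. Let $\psi_t=L_W\psi$ for $0<\sigma\le\sigma'\le\sigma_0$, with $|\psi(\cdot,\sigma')|\le\omega(\cdot,\sigma')$. Then there are numbers $\alpha_j[\psi]$ such that
\[
|\alpha_j[\psi]|\lesssim\sigma'^{\,\nu_j+\theta-\eps},\qquad\Big|\psi-\sum_{j=0}^3\alpha_j[\psi]E_j\Big|\lesssim\sigma^{-\eps}\omega(y,\sigma).
\]
They are linear in $\psi$, depend only on the behavior of $\psi$ as $\sigma\to0$, do not depend on $\theta$, and satisfy $\alpha_i[E_j]=\delta_{ij}$.
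\end{proposition}

The angular mean of $\psi$ and the rest of $\psi$ evolve separately, and we treat them in turn. In both cases we use a barrier outside the core. Let $0<m\le2$, and let $\psi$ be a bounded solution of $\psi_t=\Delta\psi+Mr^{-1}\psi_r+f$ in $\{r>R(t)\}$, where $R(t)\ge2\lambda$. Suppose that $|\psi|\le A_0r^{-m}$ on the parabolic boundary and $|f|\le(A_1r^{-2}+A_2(t))r^{-m}$. Then
\begin{equation}\label{barrier}
|\psi|\le\Big(A_0+\frac{A_1}m+\int^tA_2\Big)r^{-m},
\end{equation}
because $(\Delta+Mr^{-1}\partial_r)r^{-m}=-m(M-m)r^{-m-2}$ and $M\ge3$ in this region.

\subsection{The radial part}
We remove $E_0$ and $E_1$ by two Darboux transformations. If $w=\varphi/h$ solves \eqref{weq}, then $P=w_r/\zeta_r$ is a smooth radial function in $\R^6$, and
\begin{equation}\label{Peq}
P_t=P_{rr}+b_1P_r,\qquad b_1=b_0+2\zeta_{rr}/\zeta_r.
\end{equation}
Let $\mathcal C_R=\{r<R,\ 0<\sigma<R^2\}$.

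\begin{lemma}\label{osc}
There are $\vartheta,c_1\in(0,1)$ such that $\operatorname{osc}_{\mathcal C_{\vartheta R}}P\le(1-c_1/2)\operatorname{osc}_{\mathcal C_R}P$ for all $R^2\le\sigma_0$.
\end{lemma}

\begin{proof}
We may assume that $0\le P\le1$ in $\mathcal C_R$ and that $P\le\frac12$ at $r=\vartheta R$, $\sigma=\frac34R^2$. By Lemma \ref{structure}, $|b_1|\le C_\vartheta/R$ for $\vartheta R/2\le r\le R$. Harnack's inequality gives $P\le1-c_1$ for $r=\vartheta R$ and $\sigma\le R^2/2$, with $c_1=c_1(\vartheta)$. Hence $P\le1-c_1+c_1\bar P$, where $\bar P$ solves \eqref{Peq} in $\{r<\vartheta R\}$, vanishes on the lateral boundary, and equals $1$ at $\sigma=R^2/2$. The maximum principle gives $\bar P_r\le0$.

Let $H=\zeta-\zeta_0$, so that $0\le H\le r^2/2$. By \eqref{weq}, $H_t+H_{rr}-b_1H_r=-\partial_t\zeta_0\le0$. Since $q\gtrsim(r/R)^\kappa$ in $\mathcal C_R$, the function $G=H^{1-\kappa}$ satisfies
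\[
G_t+G_{rr}-b_1G_r\le-\kappa(1-\kappa)H^{-1-\kappa}r^2q^2\le-cR^{-2\kappa},
\]
with $c$ independent of $\vartheta$. We integrate by parts. The boundary terms vanish at $r=0$ and are nonpositive at $r=\vartheta R$, so
\[
\frac d{dt}\int_0^{\vartheta R}\bar PG_r\,dr\le\int_0^{\vartheta R}(-\bar P_r)(G_t+G_{rr}-b_1G_r)\,dr\le-cR^{-2\kappa}\bar P(0,t).
\]
The integral on the left is nonnegative, and initially at most $(\vartheta R)^{2-2\kappa}$. So $\int\bar P(0,t)\,dt\le R^2/8$ if $\vartheta$ is small. Thus $\max\bar P\le\frac12$ at some time with $\sigma\ge R^2/4$, and therefore at all later times.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap} for radial $\psi$]
Choose $\theta_0\le\frac1{16}$ with $1-c_1/2\le\vartheta^{2\theta_0}$. Let $R=\sqrt{\sigma'}/2$. We write $K$ for any quantity that is $O(\sigma'^{-\eps})$ for every $\eps>0$.

By \eqref{Wbound}, $h\gtrsim r^2\lambda^6D^{-10}$. So at time $\sigma'$ we have $|w|\le KR^{2+2\theta}(1+r^2/R^2)^5$. Since $|b_0|\lesssim1/r$, the function $e^{C(\sigma'-\sigma)/R^2}(1+r^2/R^2)^5$ is a supersolution of \eqref{weq}. Hence $|w|\le KR^{2+2\theta}$ for $r\le4R$ and all $\sigma\le\sigma'$.

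On the set $\{r\le2R,\ D\ge R/2,\ \sigma\le\sigma'-\delta(\sigma')/2\}$, interior estimates give $|w_r|/r\le KR^{2\theta}$, and hence $|P|\le KR^{2\theta}$. For earlier times we use Lemma \ref{analytic}(b). Since
\begin{equation}\label{psiw}
\psi=W_t\,w+h\,w_r/r,
\end{equation}
we obtain $|\psi|\le K\omega$ on $\{r\le2R\}\setminus\mathcal C_R$.

For $r\ge R$, let $N(t)=\sup_{r\ge R}r^{2-2\theta}|\psi|$. Then $|\varphi|\lesssim(K+N)r^{2\theta}$, and the source $f=2W\psi+W_r\varphi/r$ is $O(R^{-2}(K+N)r^{-2+2\theta})$. By \eqref{barrier} and Gronwall's inequality, $N\le K$. So $|\psi|\le K\omega$ everywhere outside $\mathcal C_R$.

Inside $\mathcal C_R$, the maximum principle gives $|P|\le KR^{2\theta}$. By Lemma \ref{osc}, $P$ has a limit $\alpha_1$ as $D\to0$, and $|P-\alpha_1|\le KD^{2\theta}$. The function $\tilde w=w-\alpha_1\zeta$ satisfies $\tilde w_r=rq(P-\alpha_1)$, and $\tilde w_t=4q(P-\alpha_1)$ at $r=0$. So it has a limit $-\alpha_0$, and
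\[
|\tilde w+\alpha_0|\le KD^{2+2\theta},\qquad|\alpha_0|\le KR^{2+2\theta},\qquad|\alpha_1|\le KR^{2\theta}.
\]
The modes $E_0$ and $E_1$ correspond to $w=-1$ and $w=\zeta$. By \eqref{psiw} and \eqref{Wbound},
\[
|\psi-\alpha_0E_0-\alpha_1E_1|\le KWD^{2\theta}\lesssim\sigma^{-\eps}\omega\quad\text{in }\mathcal C_R.
\]
Outside $\mathcal C_R$ each of the three terms obeys this bound, because $|E_0|\lesssim WD^{-2}$ and $|E_1|\lesssim W$.
\end{proof}

\subsection{The nonradial part}
Here we argue by compactness, and the limit problem is settled by the next lemma. Let $\chi_0$ be a smooth radial decreasing cut-off, equal to $1$ on $B_1$ and supported in $B_2$. Let $\Gamma_0=\log U$ and $\langle r\rangle=1+r$.

\begin{lemma}\label{liouville}
Let $\psi$ have zero angular mean and solve, in $\R^2\times(-\infty,0]$,
\[
\psi_t=\Delta\psi-\nabla\cdot(\psi\nabla\Gamma_0+U\mathbf e),\qquad\nabla\cdot\mathbf e=-\psi,\quad\operatorname{curl}\mathbf e=0.
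\]
If $|\psi|\lesssim\langle r\rangle^{-1/2}$, $|\mathbf e|\lesssim\langle r\rangle^{1/2}$ and $\int\psi\chi_0\,y\,dy=0$ at all times, then $\psi=0$.
\end{lemma}

\begin{proof}
For $r\ge10$ we view $2U\psi-\nabla U\cdot\mathbf e$ as a source for the operator $\partial_t-\Delta-\frac{4r}{1+r^2}\partial_r$. The functions $r^{-m}$, $0<m\le3.8$, are barriers as in \eqref{barrier}. The supersolution $(r^2+t-t_0)^{-1/4}$ shows that the data at time $t_0$ contribute nothing as $t_0\to-\infty$.

The source is $O(r^{-9/2})$, so $|\psi|\lesssim\langle r\rangle^{-5/2}$. Then $\mathbf e=\K_2\psi+\mathbf c(t)$ with $\mathbf c$ bounded. Now the source is $O(r^{-5})$, so $|\psi|\lesssim\langle r\rangle^{-3}$. Since $\int(\psi\nabla\Gamma_0+U\K_2\psi)=0$ by antisymmetry,
\[
\frac d{dt}\int\psi\,y\,\chi_0(y/R)\,dy=8\pi\mathbf c(t)+O(R^{-2}).
\]
The integral is $O(\ln R)$. Taking $R=2+|t|$, we get $|\int_0^t\mathbf c|\lesssim\ln(2+|t|)$.

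The function $\Psi=\psi+(\int_0^t\mathbf c)\cdot\nabla U$ solves $\Psi_t=L_U\Psi$, and its source is $O(r^{-6}\ln(2+|t|))$. For small $\eps$, the barrier $r^{-3.8}(r^2+|t|)^\eps$ gives $|\Psi|\lesssim(1+|t|)^\eps\langle r\rangle^{-3.7}$. Set
\[
g=\Psi/U-(-\Delta)^{-1}\Psi,\qquad I=\int\Psi g.
\]
Then $\Psi_t=\nabla\cdot(U\nabla g)$ and $I'=-2\int U|\nabla g|^2$. The form $I$ is the Hessian of the logarithmic Hardy--Littlewood--Sobolev functional, as used in \cite{RS}. Under stereographic projection, the map $\Psi/U\mapsto g$ multiplies spherical harmonics of degree $l\ge1$ by $1-\frac2{l(l+1)}\in\{0\}\cup[\frac23,1)$. Therefore
\[
0\le I\lesssim\int Ug^2\le\Big(\int U\frac{g^2}{r^2}\Big)^{1/3}\Big(\int Ug^2r\Big)^{2/3}\lesssim(-I')^{1/3}(1+|t|)^{4\eps/3},
\]
where the last step uses Poincar\'e's inequality on circles. If $I>0$ at some time, then $(I^{-2})'\gtrsim(1+|t|)^{-4\eps}$ at all earlier times, which is impossible. Hence $I=0$, so $\Psi$ and $\psi$ are combinations of $\partial_1U$ and $\partial_2U$. The orthogonality condition gives $\psi=0$.
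\end{proof}

\begin{proof}[Proof of Proposition \ref{gap} for $\psi$ with zero angular mean]
Write $\psi=\tilde\psi+\eta(t)\cdot\nabla W$, with $\int\tilde\psi\,\chi_0(y/\lambda)\,y\,dy=0$. Let $R=\sqrt{\sigma'}$. At the initial time, $|\eta|\lesssim\lambda^3R^{-2+2\theta}$ and $|\tilde\psi|\lesssim\omega$. We have
\[
\tilde\psi_t=\Delta\tilde\psi+\frac Mr\tilde\psi_r+f,\qquad f=2W\tilde\psi-\nabla W\cdot\mathbf e,\qquad\mathbf e=\K_2\tilde\psi+\eta'.
\]
Let $N(t)=\sup(\lambda+r)^{1/2}|\tilde\psi|$. Then $|\mathbf e(y)-\mathbf e(0)|\lesssim Nr^{1/2}$. Differentiating the orthogonality condition gives $|\mathbf e(0)|\lesssim N\lambda^{1/2}$. By \eqref{Wbound},
\begin{equation}\label{fbound}
|f|\lesssim NW(\lambda+r)^{-1/2}.
\end{equation}

We claim that, if $\sigma_0$ is small, $N$ stays below a fixed multiple of its initial value. Otherwise there is a sequence of solutions, with $\sigma'\to0$, for which $N\to0$ initially and $\max N=1$ on some initial time interval. Given $\eps_0>0$, \eqref{bubble} provides $A$ such that $W\le\eps_0r^{-2}+A$ for $r\ge A\lambda$. We take $\eps_0$ small and apply \eqref{barrier} with $m=\frac12$. It follows that $\lambda^{1/2}|\tilde\psi|\ge c$ at some point with $r\le A\lambda$, at a time $t_k$ in that interval.

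Rescale space by the value $\lambda_k$ of $\lambda$ at $t_k$, and time by $\lambda_k^2$ around $t_k$. Since $\lambda\lambda'\to0$, the rescaled $W$ tends to $U$ locally smoothly. The rescaled initial time tends to $-\infty$, for otherwise \eqref{fbound} and Gronwall's inequality would give $N(t_k)\to0$. By interior estimates, a subsequence of the rescaled functions $\lambda_k^{1/2}\tilde\psi$ converges to a nonzero limit that satisfies the hypotheses of Lemma \ref{liouville}. This contradiction proves the claim.

Thus $N\lesssim R^{-3/2+2\theta}$. For $r\ge R$, \eqref{fbound} gives $|f|\lesssim R^{-2}r^{-2+2\theta}$, so $|\tilde\psi|\lesssim r^{-2+2\theta}$ by \eqref{barrier}. These two bounds imply $|\tilde\psi|\lesssim(\lambda+r)^{-2+2\theta}$ and
\[
|\eta'|\le|\mathbf e(0)|+|\K_2\tilde\psi(0)|\lesssim R^{-1+2\theta}.
\]
So $\eta$ has a limit $(\alpha_2,\alpha_3)=O(R^{1+2\theta})$, from which it differs by $O(\sigma^{1/2+\theta})$. Since $|\nabla W|\lesssim(\lambda+r)^{-3}$, the proposition follows.
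\end{proof}

\section{The first approximation and the linear theory in $\R^n$}\label{outer}
We replace $W$ by a fixed dilation of itself, so that Lemma \ref{analytic} and Proposition \ref{gap} hold for $\sigma\le10$. They then hold uniformly for $W_\mu$ with $\mu$ near $1$. A dilation does not change the asymptotic law \eqref{lambda}.

We fix $\theta=\theta_0/2\le\frac1{32}$, then $\eps\ll\theta$, and finally we take $T$ small. Constants $C$ in exponents do not depend on $\eps$, and implicit constants do not depend on $T$. We write $s=T-t\in(0,T]$, and $z^2=z\cdot z$ for $z\in\mathbb C^{n-2}$.

\subsection{The first approximation}
Let $\tau_4$ be a real quartic form close to $z^4$, and let $\xi_2$ be a small quadratic form with values in $\R^2$. We set
\[
\bar u(y,z,t)=W_\mu\big(y-\xi(z),\,s+\tau(z)\big),\qquad\tau=\frac{\tau_4}{1+z^4},\quad\xi=\frac{\xi_2}{1+z^4}.
\]
From now on $E_j$ denotes the corresponding mode of $W_\mu$, evaluated at the same point. We also set
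\[
\ell(s)=s^{1/4+2\eps},\qquad\Omega_s=\{|\im z|<\ell(s)\},\qquad\bs=s+\frac{|\re z|^4}{1+|\re z|^4},\qquad\omega=\omega(y,\bs).
\]
A prime means that $s$ is replaced by $s'$. For $z\in2\Omega_s$,
\begin{equation}\label{inside}
|\tau(z)-\tau(\re z)|\lesssim\ell\bs^{3/4}\le T^\eps\bs^{1+\eps},\qquad|\im\xi|\lesssim\ell\bs^{1/4}\le T^\eps\bs^{1/2+\eps},\qquad|\xi|\lesssim\bs^{1/2}.
\end{equation}
By Lemma \ref{analytic}(a), $\bar u$ and $E_j$ are therefore holomorphic in $z\in2\Omega_s$, and
\begin{equation}\label{Ebound}
|\bar u|+\sqrt s\,|\nabla_y\bar u|+\bs^{\nu_j}\big(|E_j|+\sqrt s\,|\nabla_yE_j|\big)\lesssim\frac{\bs^{-C\eps}}{\bs+r^2}\le\bs^{-\theta-C\eps}\omega.
\end{equation}
On $\Omega_s$, each derivative in $z$ costs at most a factor $\ell^{-1}$.

For fixed $z$, $\bar u$ solves the planar system. Let $S_z(s,s')$, $s<s'$, be the propagator of $\psi_t=L_{\bar u}\psi$ in $\R^2$.

\begin{lemma}\label{slices}
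There are linear functionals $\alpha_j(z,s')$, holomorphic in $z\in2\Omega_{s'}$, such that $\alpha_i(z,s')E_j=\delta_{ij}$. The operator $Q_z(s,s')=S_z(s,s')-\sum_jE_j\,\alpha_j(z,s')$ is holomorphic in $z\in2\Omega_s$. If $|f(y)|\le\omega'$, then
\[
|\alpha_j(z,s')f|\lesssim\bs'^{\,\nu_j+\theta-C\eps},\qquad|Q_zf|+\min(s,s'-s)^{1/2}|\nabla_yQ_zf|\lesssim\bs^{-C\eps}\omega.
\]
If also $\sqrt{s'}|\nabla f|\le\omega'$, the minimum may be replaced by $s$.
\end{lemma}

\begin{proof}
Let $\sigma'=s'+\tau(z)$, $\sigma_1=s'+\tau(\re z)$ and $\delta=\delta(\sigma_1)$. Let $\psi$ be the solution in Lemma \ref{analytic}(b) with $\xi=\xi(z)$. By \eqref{inside}, the function
\[
\Psi(y,\sigma)=\psi\big(y+\xi(z),\sigma'-\sigma\big)
\]
is defined for real $y$ and for real $\sigma$ near $\sigma_1-\delta/2$. There it solves the linearized equation around $W_\mu$, which has real coefficients. We continue it down to $\sigma=0$ and put $\alpha_j(z,s')f=\alpha_j[\Psi]$. This is holomorphic in $z$, because the real time at which we evaluate $\Psi$ can be kept fixed when $z$ varies slightly.

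We now restart Lemma \ref{analytic}(b) from real times. It extends $\Psi-\sum\alpha_jE_j$, with the bound of Proposition \ref{gap}, to the points $(y-\xi(z),s+\tau(z))$ with $s\le s'-3\delta/4$. By the identity theorem and uniqueness, $S_zf=\Psi(\cdot-\xi(z),s+\tau(z))$. This proves the estimate for such $s$. For the remaining $s$, we bound $S_zf$ by Lemma \ref{analytic}(b) and $E_j\alpha_jf$ by \eqref{Ebound}.
\end{proof}

\subsection{An approximate inverse}
We invert $\mathcal L=\partial_t-L_{\bar u}-\Delta_z$ up to a small error. All functions below are continuous, holomorphic in $z\in\Omega_s$, and real for real $z$. Let
\[
\|f\|_s=\sup_{\R^2\times\Omega_s}\Big(1-\frac{|\im z|}{\ell}\Big)^{1/4}\frac{|f|}\omega,\qquad\chi(z)=e^{-z^8}.
\]
Given $f$ at time $s'$, we define, for $0\le s<s'$,
\[
A_j(\cdot,s)=e^{(s'-s)\Delta_z}\big[\alpha_j(z,s')f(\cdot,z)\big].
\]
Let $\pi_j=\pi_j[f,s']$ be the Taylor polynomial of degree $4\nu_j$ of $A_j(\cdot,0)$ at $z=0$. The polynomial $P_j=e^{-s\Delta_z}\pi_j$ solves the heat equation at all times. We set
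\[
c_j=\mathbf 1_{s<s'}A_j-\chi P_j,\qquad G_{s'}f=\sum_jc_jE_j+\mathbf 1_{s<s'}Q_z(s,s')\,e^{(s'-s)\Delta_z}f.
\]
Subtracting $P_j$ makes $c_j$ vanish at the singular point to the order needed to compensate for the growth of $E_j$. The function $G_{s'}f$ jumps by $f$ at $s=s'$. At all other times $\mathcal LG_{s'}f=\mathcal E_{s'}f$, where
\begin{align*}
\mathcal E_{s'}f={}&\sum_j\big[(2\nabla\chi\cdot\nabla P_j+P_j\Delta\chi)E_j-2\nabla c_j\cdot\nabla_zE_j-c_j\Delta_zE_j\big]\\
&-\mathbf 1_{s<s'}\big(2\nabla_zQ_z\cdot\nabla_z+\Delta_zQ_z\big)e^{(s'-s)\Delta_z}f.
\end{align*}

\begin{proposition}\label{green}
Let $\|f\|_{s'}\le1$. The coefficients of degree $k$ of $\pi_j[f,s']$ are
\begin{equation}\label{coef}
O\big(s'^{\,\nu_j-k/4+\theta-C\eps}\big).
\end{equation}
Put $J=(s'/(s'-s))^{3/4}$ for $s<s'$, and $J=1$ for $s>s'$. Then, on $\R^2\times\Omega_s$,
\[
|G_{s'}f|+\sqrt s\,|\nabla G_{s'}f|\lesssim J\,(s'\bs)^{-C\eps}\omega,\qquad|\mathcal E_{s'}f|\lesssim J\,s'^{-C\eps}s^{-3/4-C\eps}\omega.
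\]
If $|f|+\sqrt{s'}|\nabla f|\le\omega'$, the factor $J$ can be omitted. The same statements hold with $2\theta$ in place of $\theta$, also in the weight.
\end{proposition}

\begin{proof}
The heat semigroup acts on each plane $\im z=\text{const}$. It preserves the weights up to a constant, because
\[
\bs'(z_1)\lesssim\bs'(z_2)\big(1+|z_1-z_2|^2/s'\big)^2.
\]
For $s<s'$ and $z\in\Omega_s$ we have $1-|\im z|/\ell'\gtrsim(s'-s)/s'$. A derivative of the heat kernel costs $(s'-s)^{-1/2}$. These two facts produce the factor $J$. With Lemma \ref{slices}, they give the bound for the last term of $G_{s'}f$, and
\[
|A_j|+\sqrt s\,|\nabla A_j|\lesssim Js'^{-C\eps}\bs'^{\,\nu_j+\theta}.
\]
For $|z|\le\ell'/4$ and $0\le s<s'$, Cauchy's formula gives $|\nabla^kA_j|\lesssim s'^{\,\nu_j+\theta-C\eps}\ell'^{-k}$. This proves \eqref{coef}. We claim that
\begin{equation}\label{cj}
|c_j|+\sqrt s\,|\nabla c_j|\lesssim Js'^{-C\eps}\bs^{\nu_j+\theta}.
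\end{equation}

Suppose first that $\bs\ge c\ell'^4$, with $c$ a small constant. This includes all $s>s'$. Then $\bs'\lesssim s'^{-8\eps}\bs$, which settles the term $A_j$. By \eqref{coef}, the term $\chi P_j$ contributes at most
\[
\sum_{k\le4\nu_j}s'^{\,\nu_j-k/4+\theta-C\eps}\,\bs^{k/4}\lesssim s'^{-C\eps}\bs^{\nu_j+\theta}.
\]
Suppose now that $\bs\le c\ell'^4$, and put $Z=|z|+\sqrt s\lesssim\bs^{1/4}$. The polynomial $P_j$ is the parabolic Taylor polynomial of $A_j$ of degree $4\nu_j$. Hence
\[
|A_j-P_j|+Z|\nabla(A_j-P_j)|\lesssim s'^{\,\nu_j+\theta-C\eps}(Z/\ell')^{4\nu_j+1}\lesssim s'^{-C\eps}\bs^{\nu_j+\theta},
\]
since $\theta\le\frac14$. The term $(1-\chi)P_j$ contributes $O(Z^8)=O(\bs^2)$. This proves \eqref{cj}, and \eqref{Ebound} then gives the bound for $G_{s'}f$.

In $\mathcal E_{s'}f$, the derivatives of $E_j$ and $Q_z$ are estimated by Cauchy's formula on $2\Omega_s$. They produce the factor $\ell^{-1}s^{-1/2}+\ell^{-2}\lesssim s^{-3/4-C\eps}$. Finally, $2\nabla\chi\cdot\nabla P_j+P_j\Delta\chi=O(\bs^{3/2})$, so the first term is $O(\omega)$.
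\end{proof}

\subsection{The attraction between cross-sections}
Let $\mathcal Rf=\K_nf-(\K_2f,0)$, where $\K_2$ acts on $y$ at fixed $z$.

\begin{lemma}\label{field}
Let $f$ be holomorphic for $|\im z|<\ell_1$, with $|f|\le(s+r^2)^{-1+\theta}$. Then
\[
|\K_nf|\lesssim s^{-1/2+\theta},\qquad|\mathcal Rf|\lesssim s^{-3/8+\theta}(\ell_1-|\im z|)^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $k_n$ be the kernel of $\K_n$. Then $\int|k_n|\,dz\lesssim|y|^{-1}$, which gives the first bound. Since $\int k_n\,dz=(k_2,0)$,
\[
\mathcal Rf(y,z)=\int_{\R^n}k_n(y-y',z')\big[f(y',z-z')-f(y',z)\big]\,dy'dz'.
\]
By Cauchy's formula, the bracket is at most $C(s+|y'|^2)^{-1+\theta}\big(|z'|/(\ell_1-|\im z|)\big)^{1/4}$. It remains to note that
\[
\int|k_n(y,z')|\,|z'|^{1/4}dz'=C|y|^{-3/4},\qquad\int\frac{dy'}{|y-y'|^{3/4}(s+|y'|^2)^{1-\theta}}\lesssim s^{-3/8+\theta}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

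\subsection{The fixed point}
The function $u=\bar u+\psi$ solves \eqref{KS} if and only if $\mathcal L\psi=\mathcal N(\psi)$, where
\[
\mathcal N(\psi)=\Delta_z\bar u-\nabla\bar u\cdot\mathcal R\bar u-\nabla\bar u\cdot\mathcal R\psi-\nabla\psi\cdot\mathcal R\bar u-\nabla\psi\cdot\K_n\psi+\psi^2.
\]
We measure sources and solutions by
\[
\|F\|_\star=\sup_ss^{1-\theta/2}\|F(s)\|_s,\qquad\|\psi\|_{\star\star}=\sup_s\sup_{\R^2\times\Omega_s}\frac{|\psi|+\sqrt s\,|\nabla\psi|}{\bs^{-\theta/8}\,\omega}.
\]

\begin{proposition}\label{nonlinear}
Let $|\psi_0|+\sqrt T|\nabla\psi_0|\le T^{-\theta/16}\omega$ on $\R^2\times\Omega_T$. There are real polynomials $\Pi_j$ of degree at most $4\nu_j$ and a solution $u=\bar u+\psi$ of \eqref{KS} on $[0,T)$ such that $\|\psi\|_{\star\star}<\infty$ and
\[
\psi|_{t=0}=\psi_0-\chi\sum_jE_j\,e^{-T\Delta_z}\Pi_j.
\]
The coefficients of degree $k$ of $\Pi_j-\pi_j[\psi_0,T]$ are $O(T^{\nu_j-k/4+3\theta/2-C\eps})$. The $\Pi_j$ depend continuously on $(T,\mu,\tau_4,\xi_2)$ and on $\psi_0$, for locally uniform convergence.
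\end{proposition}

\begin{proof}
We look for
\[
\psi=G_T\psi_0+\int_0^TG_{s'}F(s')\,ds'.
\]
It suffices to solve
\begin{equation}\label{fixed}
F=\mathcal N(\psi)-\mathcal E_T\psi_0-\int_0^T\mathcal E_{s'}F(s')\,ds'.
\end{equation}
Uniformly in $s$, we have $\int_0^TJs'^{-1+\theta/2-C\eps}ds'\lesssim T^{\theta/2-C\eps}$. Proposition \ref{green} therefore gives
\[
N:=\|\psi\|_{\star\star}\lesssim T^{-\theta/16-C\eps}+\|F\|_\star.
\]
It also shows that the last two terms in \eqref{fixed} have norms $O(T^{1/8})$ and $O(T^{1/8}\|F\|_\star)$.

By \eqref{Ebound} and Lemma \ref{field}, on $\R^2\times\Omega_s$ we have
\begin{gather*}
|\nabla\bar u|+|\Delta_z\bar u|\lesssim s^{-1/2-\theta-C\eps}\omega,\qquad|\mathcal R\bar u|\lesssim s^{-7/16-C\eps},\\
|\K_n\psi|\lesssim Ns^{-1/2+7\theta/8},\qquad|\mathcal R\psi|\lesssim Ns^{-7/16+7\theta/8-C\eps}\big(1-|\im z|/\ell\big)^{-1/4}.
\end{gather*}
Hence
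\[
\|\mathcal N(\psi)\|_s\lesssim s^{-15/16-\theta-C\eps}(1+N)+s^{-1+3\theta/4}N^2.
\]
As $\theta\le\frac1{32}$, this gives $\|\mathcal N(\psi)\|_\star\lesssim T^{\theta/4}(1+N)^2$. The same estimates bound the Lipschitz constant of $\mathcal N$ on the ball of radius $N$ by $CT^{\theta/4}(1+N)$. For small $T$, the right-hand side of \eqref{fixed} is thus a contraction of $\{\|F\|_\star\le1\}$.

The formula for $\psi|_{t=0}$ holds with
\[
\Pi_j=\pi_j[\psi_0,T]+\int_0^T\pi_j[F(s'),s']\,ds',
\]
and \eqref{coef} bounds the integral. For the continuity, observe that a sequence of functions of $y$ that is bounded by $\omega$ and converges locally uniformly also converges in the weighted norm with exponent $2\theta$. Lemma \ref{slices} holds in that norm too. By dominated convergence, each Picard iterate of \eqref{fixed} depends continuously on the data, locally uniformly. The iterates converge uniformly with respect to the data, so $\Pi_j$ is continuous.
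\end{proof}

\subsection{The choice of the parameters}
It remains to arrange that $\Pi_j=0$ for all $j$.

\begin{proof}[Proof of Theorem \ref{main}]
\underline{First Step:} Fix $T_0$ small and let $\beta=T_0^{5\theta/4}$. Our parameter is $p=(p_0,\dots,p_3)$, where $p_j$ is a real polynomial in $z$ of degree at most $4\nu_j$. Put
\[
\hat p_j(z)=\beta\,T_0^{\nu_j}\,p_j(T_0^{-1/4}z).
\]
There is a unique decomposition
\[
\hat p_0=t_0+\hat a(z)+4z^2\,(z_0\cdot z)+\hat\tau_4(z),\qquad(\hat p_2,\hat p_3)=y_0+Bz+\xi_2(z).
\]
Here $t_0$, $y_0$, $z_0$ and the matrix $B$ are constant, $\hat\tau_4$ is a quartic form, and $\xi_2$ is a quadratic form. The polynomial $\hat a$ is the sum of a linear form, a quadratic form and a harmonic cubic form. Such sums form a space of dimension $\binom{n-1}2+\binom n3=d$.

Let $a$ be the part of $p_0$ that corresponds to $\hat a$. We let $p$ range over the product $\mathcal P$ of $B^d\ni a$ and the closed unit ball in the other components. The family in the theorem is
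\[
f_a(x)=e^{-x\cdot x}\,W\Big(y,\ T_0+\frac{z^4+\hat a(z)}{1+z^4}\Big).
\]
The other components of $p$ determine a rigid motion $\iota$ and the approximation $\bar u$, through $\xi_2$ and
\begin{gather*}
\iota(x)=e^{\mathbf B}x+(y_0,z_0),\qquad\mathbf B(y,z)=(Bz,-B^{\mathsf T}y),\\
T=T_0-t_0,\qquad\tau_4=z^4-\hat\tau_4,\qquad\mu=1-\hat p_1.
\end{gather*}

\underline{Second Step:} Let $D^2=\bs+r^2$ at $s=T$. We claim that, on $\R^2\times\Omega_T$,
\begin{equation}\label{data}
f_a\circ\iota-\bar u|_{t=0}=\chi\sum_j\hat p_jE_j+e,\qquad|e|+\sqrt T|\nabla e|\lesssim T^{-C\eps}D^{-2}\min(1,D)^{4\theta}.
\end{equation}
By Lemma \ref{analytic}(a), $f_a$ is holomorphic, with Gaussian decay, in
\[
\mathcal O=\{|\im y|<T_0^{1/2+\eps},\ |\im z|<2\ell(T_0)\}.
\]
Since $|B|\lesssim\beta T^{1/4}$, the motion $\iota$ maps $\frac34\mathcal O$ into $\frac45\mathcal O$. By Cauchy's formula, it suffices to bound $e$ on $\frac34\mathcal O$.

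Where $D\ge c$, for a small constant $c$, each term is $O(T^{-C\eps}D^{-2})$. Where $D\le c$, we have $|z|\lesssim\bs^{1/4}$ and
\[
\iota(y,z)=\Big(y+y_0+Bz+O(\beta^2\bs^{1/2}),\ z+z_0+O\big((\beta r+\beta^2)\bs^{1/4}\big)\Big).
\]
So in both $f_a\circ\iota$ and $\bar u$, the arguments of $W_\mu(y,\sigma)$ are displaced from their values at $p=0$ by $O(\beta)$ in $\mu$, $O(\beta\bs^{1/2})$ in $y$, and $O(\beta\bs)$ in $\sigma$. We expand to first order, using Lemma \ref{analytic}(a). The Gaussian factor, $\chi$ and $(1+z^4)^{-1}$ are $1+O(D)$. The result is $\chi\sum\hat p_jE_j$, with an error $O(T^{-C\eps}(\beta^2+D)D^{-2})$. Since $\beta^2\le T^{2\theta}\le D^{4\theta}$, this proves \eqref{data}.

\underline{Third Step:} Let $\Phi_t$ be the flow of \eqref{KS}. We choose first $t_1>0$ and then $\delta_0$, both depending on $T_0$, so that $\Phi_{t_1}g_a$ is holomorphic in $\frac9{10}\mathcal O$ and arbitrarily close to $f_a$ in the norm $\sup(1+|\re x|^2)|\cdot|$ on that tube.

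Indeed, the local theory in this space of holomorphic functions shows that $\Phi_{t_1}f_a$ is close to $f_a$ for small $t_1$. We then solve the equation for $\Phi_tg_a-\Phi_tf_a$ in the growing tubes $\frac t{t_1}\cdot\frac9{10}\mathcal O$. From the tube at time $t'$ to the tube at time $t$, the heat semigroup has norm at most $C(t_1)$, and its gradient has norm at most $C(t_1)(t-t')^{-1/2}$. For small $\delta_0$, Picard iteration gives a solution of size $O(\delta_0)$ on $[0,t_1]$, which is continuous in $a$.

Consequently \eqref{data} also holds for
\[
\psi_0=(\Phi_{t_1}g_a)\circ\iota-\bar u|_{t=0}.
\]

\underline{Fourth Step:} By \eqref{Ebound}, the sum in \eqref{data} is $O(\beta T^{-\theta-C\eps}\omega)$. Also $e=O(T^{-C\eps}\omega)$, and the same bounds hold for $\sqrt T$ times the gradients. So Proposition \ref{nonlinear} applies for every $p\in\mathcal P$. Define
\[
\widetilde\Pi_j(z)=\beta^{-1}T_0^{-\nu_j}\,\Pi_j(T_0^{1/4}z).
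\]
There are three contributions to $\widetilde\Pi_j$.
\begin{itemize}
\item Since $\alpha_iE_j=\delta_{ij}$, the sum in \eqref{data} contributes the rescaled Taylor polynomial of $e^{T\Delta_z}(\chi\hat p_j)$. This equals $p_j+O(T^{1/2})$.
\item By \eqref{coef} with exponent $2\theta$, the term $e$ contributes $O(\beta^{-1}T^{2\theta-C\eps})$.
\item By Proposition \ref{nonlinear}, the rest is $O(\beta^{-1}T^{3\theta/2-C\eps})$.
\end{itemize}
Thus $\widetilde\Pi(p)=p+O(T^{\theta/4-C\eps})$. For small $T_0$, the continuous map $p\mapsto p-\widetilde\Pi(p)$ sends $\mathcal P$ into itself. By Brouwer's theorem there is $p$ for which all $\Pi_j$ vanish.

For this $p$, the solution $\bar u+\psi$ has the datum $(\Phi_{t_1}g_a)\circ\iota$. By uniqueness it is the solution issued from $g_a$, up to the rigid motion $\iota$ and the time shift $t_1$. The bound $\|\psi\|_{\star\star}<\infty$ is \eqref{expansion}, with $W_\mu$ as the planar solution.

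\underline{Fifth Step:} The remainder in \eqref{expansion} is $O(\sigma^{-1+7\theta/8})=o(\lambda(\sigma)^{-2})$. So (ii) follows from the planar asymptotics and the monotonicity of $W(0,\sigma)$. By \eqref{Ebound},
\[
|u|\lesssim\sigma^{-\theta/8}(\sigma+r^2)^{-1}
\]
on bounded sets. Since $\sigma\gtrsim\min(1,|z|^4)$, this gives (iii).

The expansion \eqref{expansion} also shows that $u$ is bounded where $|z|\ge c$. Where $r\ge c$, it gives $|u|\lesssim s^{-\theta/8}$. Splitting the integral for $\K_nu$ into $\{r\ge c/2\}$ and $\{r<c/2\}$, and integrating the kernel in $z$ first, we get $|\K_nu|\lesssim s^{-\theta/4}$ for $r\ge c$. In this region $u$ therefore solves the linear equation $u_t=\Delta u-\K_nu\cdot\nabla u+u\cdot u$. Both its coefficients and $u$ itself belong to $L^8_tL^\infty_x$. The interior $L^\infty$ estimate shows that $u$ is bounded for $r\ge2c$ up to time $T$. This proves (i).
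\end{proof}

\begin{remark}\label{even}
Suppose that only even polynomials $a$ are used and that the functions $g_a$ are even in $z$. Restrict $p$ to even polynomials. Then $z_0=0$ and $B=0$, and every object in the proof is even in $z$, including $\Pi_j$. So the theorem holds in this class with $d=\binom{n-1}2$, which is $1$ when $n=3$.
\end{remark}

\end{document}
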